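# Black hole formation and weak turbulence near anti-de Sitter space for the Einstein–scalar field equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that anti-de Sitter space is nonlinearly unstable for the spherically symmetric Einstein–massless scalar field equations in 3+1 dimensions, with Dirichlet conditions at infinity. We construct smooth data of size $\varepsilon$, in a norm above the scaling-critical regularity, which form a trapped sphere after a time of order $\varepsilon^{-2}$. This time scale is optimal. For every integer $s\ge3$ we also construct smooth solutions whose $H^s$ norm is initially smaller than $\varepsilon$ and later larger than $\varepsilon^{-1}$. Both results follow from a blueshift cascade, which we control by rewriting the system as a single nonlocal transport equation.

## 1 Introduction

The goal of this paper is to prove the instability of the anti-de Sitter space-time (AdS) as a spherically symmetric solution of
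$$\mathrm{Ric}(g)=-3g+2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0, \tag{1.1}$$
with the reflecting condition $\phi=0$ at conformal infinity.

We first recall where the problem comes from. Dafermos and Holzegel [13] conjectured that, under reflecting boundary conditions, arbitrarily small perturbations of AdS can form black holes; see also Anderson [1]. Bizoń and Rostworowski [3] studied (1.1) numerically. They observed that data of size $\varepsilon$ transfer energy to high frequencies and collapse after a time of order $\varepsilon^{-2}$. Maliborski and Rostworowski [19] then found formal time periodic solutions which escape this fate. For semilinear toy models on $\mathbb S^3$, periodic solutions were constructed by Chatzikaleas and Smulevici [5], Berti, Langella and Silimbani [2], and Silimbani [23]. Here we address the stability question behind these works, for the system (1.1) itself.

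### 1.1 Main results

We use the coordinates of [3]:
$$g=\frac{-c^2dt^2+dx^2}{A\cos^2x}+r^2g_{\mathbb S^2},\qquad r=\tan x,\qquad 0\le x<\frac\pi2 .$$
Set $\Phi=\phi_x$, $\Pi=\phi_t/c$, $k(x)=\cos^3x/\sin x$, and define the mass $m$ by $A=1-2mk$. Then (1.1) reduces to
$$\Phi_t=(c\Pi)_x,\quad \Pi_t=\frac{(r^2c\Phi)_x}{r^2},\quad m_x=\frac A2r^2(\Phi^2+\Pi^2),\quad \frac{c_x}c=-\frac{2mk'}A, \tag{1.2}$$
with $m(t,0)=0$ and $\phi(t,\pi/2)=0$. The condition $c(t,\pi/2)=1$ makes $t$ the time at infinity. AdS is the solution $\Phi=\Pi=0$.

We call data $(\Phi,\Pi)$ *admissible* if they vanish near $x=\pi/2$ and extend smoothly across $x=0$, with $\Phi$ odd and $\Pi$ even. We use two norms on $(0,\pi/2)$:
$$\|(\Phi,\Pi)\|_p=\|(r\Phi)_x\|_{L^p}+\|(r\Pi)_x\|_{L^p},\qquad \|(\Phi,\Pi)\|_{\mathcal H^s}^2=\sum_{j<s}\int\big(|\partial_x^j\Phi|^2+|\partial_x^j\Pi|^2\big)\sin^2x\,dx .$$

**Theorem 1.1 (Black hole formation).** *There exist $p\in(1,2)$ and $C,\varepsilon_0>0$ such that the following holds for all $\varepsilon\in(0,\varepsilon_0)$.*

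*(i) There are admissible data supported in $[\frac14,\frac54]$, with $\|(\Phi,\Pi)\|_p\le\varepsilon$, and a time $T\le C\varepsilon^{-2}$, such that the solution is smooth on $[0,T]$ and the future Cauchy development of the slice $\{t=T\}$ contains a trapped sphere.*

*(ii) For all admissible data with $\|(\Phi,\Pi)\|_p\le\varepsilon$, the solution is smooth and satisfies $\|(\Phi,\Pi)(t)\|_p\le C\varepsilon$ for $0\le t\le C^{-1}\varepsilon^{-2}$.*

The second result concerns data which are small in an arbitrarily high Sobolev norm.

**Theorem 1.2 (Weak turbulence).** *Let $s\ge3$ be an integer and $\varepsilon>0$. There are admissible data supported in $[\frac14,\frac54]$ and a time $T$ such that the solution is smooth on $[0,T]$, satisfies $1-A\le\varepsilon$ there, and*
$$\|(\Phi,\Pi)(0)\|_{\mathcal H^s}\le\varepsilon,\qquad \|(\Phi,\Pi)(T)\|_{\mathcal H^s}\ge\varepsilon^{-1}.$$

Some comments are in order.

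1. (The norm) For $p=1$, $\|\cdot\|_p$ corresponds to the scale invariant bounded variation norm of Christodoulou [9]. Since $p>1$, the data in Theorem 1.1(i) are small in a subcritical sense: $\phi$ is $O(\varepsilon)$ in $C^{1,\gamma}\cap H^{3/2+\gamma}$, with $\gamma=1-1/p$.
2. (Time scale) Item (ii) shows that AdS is Cauchy stable in this norm, and that the time $\varepsilon^{-2}$ observed in [3] is sharp.
3. (Black holes) By the Raychaudhuri equation, $r$ decreases along the outgoing light cone of a trapped sphere. Such a sphere is therefore invisible from infinity.
4. (What remains open) Our $p$ is close to $1$, and the profile of the data depends on $\varepsilon$. We do not prove collapse for data small in $\mathcal H^s$ with $s$ large, nor for generic data.

**Related literature.** Moschidis proved the instability of AdS for the Einstein–null dust system with an inner mirror [20], and for the Einstein–massless Vlasov system with data small in a scale invariant norm [21]. In lectures [22] he has announced a proof of the conjecture for the spherically symmetric Einstein–scalar field system. We know of no written account, so we cannot compare its hypotheses with those of Theorem 1.1.

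Kehle and Moschidis [17] proved Sobolev norm inflation, in the sense of [11], for a quasilinear wave equation on a fixed Schwarzschild–AdS background. They note that the construction of weakly turbulent perturbations of AdS which are small at high regularity is open for every matter model. Theorem 1.2 gives such perturbations, in the same sense of norm inflation. For the Fourier analysis of (1.2) see [6], and for local well-posedness near infinity see [16].

We borrow several ideas. The energy gain of a beam travelling behind other beams, the hierarchy of scales, and the use of a last beam to produce the trapped sphere are due to Moschidis [20, 21]; see also the heuristics in [12]. Our unknown $U$ is an AdS analogue of Christodoulou's variable $\partial_r(r\phi)$ in [7]. Section 6 is a short pulse argument in the spirit of [8, 10, 18]. The use of a small Hölder exponent to make the interaction of distant scales dominant comes from Elgindi and Jeong [15] and Elgindi [14]. The passage from a large Lagrangian deformation to norm inflation follows an idea of Bourgain and Li [4].

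### 1.2 Ideas of proof

We place ingoing waves at $x>0$ and outgoing waves at $x<0$. For a suitable unknown $U$, the system (1.2) and both reflection laws become
$$U_t-cU_x=c_xY,\qquad U(x+\pi)=-U(x),$$
where $Y$ is $U$ minus a local average of $U$. The linear flow is an exact translation. Along a light ray, oscillations of $U$ are compressed and amplified by the blueshift factor $\beta=\exp\int c_x\,dt$.

Fix a reference ray. At distance $e^{-y}$ *ahead* of it we put an oscillation of amplitude $ae^{-\alpha y}$, for all $1\le y\le J$. When the ray moves inwards, this matter is inside it and blueshifts it. When the ray moves outwards, the matter is outside it and causes almost no redshift. Thus the squared amplitude $\mu$ at scale $y$ obeys, roughly,
$$\partial_t\mu(t,y)=\mu(t,y)\int_0^y\mu(t,y')\,dy',\qquad\mu(0,y)=a^2e^{-2\alpha y}.$$
For $J=\infty$ this model blows up at time $4\alpha a^{-2}$. Up to that time $\int\mu\,dt=4\alpha$ at every scale. So, if $\alpha$ is small, small scales are amplified enormously while the interaction of each scale with itself stays perturbative.

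In Section 4 we bound all errors by this self-interaction. In Section 5 we prove a self-improving estimate for it. In Section 6 the blueshift makes a very thin pulse, placed just behind the reference ray, collapse. In Section 7 it amplifies a wave packet.

*Notation.* We write $u\lesssim v$ if $u\le Cv$ with an absolute constant $C$, and $u\asymp v$ if $u\lesssim v\lesssim u$. Any other dependence is shown by a subscript or stated explicitly.

## 2 Functional setting

### 2.1 Reduction to a transport equation

Let $\mathcal X$ be the space of real $U\in C^1(\mathbb R)$ such that
$$U(x+\pi)=-U(x),\qquad\int_{-\pi/2}^{\pi/2}U(x)e^{ix}dx=0 .$$
For $U\in\mathcal X$ define
$$R(x)=\frac1{\sin2x}\int_{-x}^x\cos(x+x')\,U(x')\,dx',\qquad Y=U-R. \tag{2.1}$$
The integrand is $\pi$-periodic in $x'$ with mean zero, so the lower limit can be replaced by any point of $-x+\pi\mathbb Z$. Hence $R(x)$ is an *average* of $U$ over the interval $\mathcal I_x$ joining $x$ to its mirror image in the nearest point of $\frac\pi2\mathbb Z$. The weight is nonnegative and $\lesssim|\mathcal I_x|^{-1}$, and $|\mathcal I_x|\asymp|\sin2x|$. In particular $Y$ is $C^1$ and vanishes on $\frac\pi2\mathbb Z$. Differentiating (2.1) gives
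$$R'(x)=\frac{\cos(2x)\,Y(x)+Y(-x)}{\sin2x}. \tag{2.2}$$

Write $R=\phi-\chi$ with $\phi$ even and $\chi$ odd, and set $\Phi=\phi'$, $\Pi=\chi'/r^2$. Then $\phi(\pi/2)=0$, and (2.2) says that $Y=r(\Phi+\Pi)$. Therefore
$$U=r(\Phi+\Pi)+\phi-\chi=\frac{(\phi\sin x)'}{\cos x}+\frac{(\chi\cos x)'}{\sin x}=:\mathcal T(\phi,\chi). \tag{2.3}$$
Conversely, admissible data define $U\in\mathcal X$ by (2.3), with $\phi=-\int_x^{\pi/2}\Phi$ and $\chi=\int_0^xr^2\Pi$. By (2.2) and Hardy's inequality, for $1<p<\infty$,
$$\|(\Phi,\Pi)\|_p\asymp_p\|U_x\|_{L^p(-\pi/2,\pi/2)}.$$

On $[-\frac\pi2,\frac\pi2]$ we define the odd function $m$ and the even functions $A=1-2mk$ and $c$ by
$$m_x=\frac A4\big(Y(x)^2+Y(-x)^2\big),\qquad m(0)=0,\qquad\frac{c_x}c=-\frac{2mk'}A. \tag{2.4}$$
We extend $c$ with period $\pi$. Since $k'$ vanishes to second order at $\pm\pi/2$, the extension is $C^2$.

**Lemma 2.1 (Transport form).** *The system (1.2), with its boundary conditions, is equivalent to (2.4) and*
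$$U_t-cU_x=c_xY,\qquad U(t)\in\mathcal X. \tag{2.5}$$
*The total mass $M=m(t,\pi/2)$ is conserved.*

*Proof.* The first two equations of (1.2) read $(\phi_t,\chi_t)=(c\Pi,cr^2\Phi)$. Both $\mathcal T(\Pi,r^2\Phi)$ and $U_x$ equal $r(\Phi'+\Pi')+(2+r^2)\Phi+\Pi$. Hence
$$\mathcal T(c\Pi,cr^2\Phi)=cU_x+c_xY. \tag{2.6}$$
Since $\mathcal T$ is injective on bounded pairs of the given parities, the equivalence follows.

The function $Z=m_t-cAr^2\Phi\Pi$ satisfies $Z_x=-kr^2(\Phi^2+\Pi^2)Z$ and $Z(t,0)=0$. So $Z=0$, which is the momentum constraint of (1.1). At $x=\pi/2$ it gives $M_t=0$. ∎

Let $X(t,\xi)$ be the light rays: $X_t=-c(t,X)$, with $X_\xi=1$ at the initial time. Set
$$\beta=1/X_\xi,\qquad W=\beta^{-2}U_x(t,X),\qquad Q=c_{xx}Y-c_xR_x .$$
Since $(c_xY)_x=c_xU_x+Q$, along each ray
$$\partial_t\log\beta=c_x,\qquad\partial_tW=\beta^{-2}Q. \tag{2.7}$$
If $|m|\le|x|/10$, then $A\ge1/2$, and (2.4) gives, on $[-\frac\pi2,\frac\pi2]$,
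$$|c_x|\asymp c\,\frac{|m|\cos^2x}{x^2},\qquad xc_x\ge0,\qquad|c_{xx}|\lesssim c\,\frac{Y(x)^2+Y(-x)^2+|m/x|}{x^2}. \tag{2.8}$$

### 2.2 Local theory

In this subsection $c(t,\pi/2)=1$, so that $c\le1$.

**Proposition 2.2 (Local existence).** *For data in $\mathcal X$, (2.5) has a unique solution in $C([0,\tau];\mathcal X)$, where $\tau>0$ depends only on the $C^1$ norm of the data. On compact intervals of existence the solution depends continuously on the data in $C^1$. Among solutions bounded in $C^1$, the dependence is Lipschitz in $L^\infty$. For admissible data the solution is smooth for $|x|\le\pi/2$ as long as it exists.*

*Proof.* Let $U$ range in a bounded subset of $\mathcal X$. Then $Y/x$ is continuous and bounded. The equation for $m$ is linear, and it shows that $m/x^3$ is continuous and bounded. Since $k'\le0$,
$$A\ge\exp\Big(-\frac12\int_0^{\pi/2}k\,\big(Y(x)^2+Y(-x)^2\big)dx\Big).$$
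Thus $A$ and $c$ are bounded below, and $U\mapsto c$ is Lipschitz from $C^1$ to $C^2$. It is also Lipschitz from $L^\infty$ to $C^1$, because $|\tilde Y^2-Y^2|\le C|x|\,\|\tilde U-U\|_\infty$.

For given $c$, the linear equation (2.5) is solved along characteristics, since $U\mapsto c_xY$ is bounded on $C^1$. To check the moment conditions, extend $U\mapsto Y$ by zero on the span of $\cos x$ and $\sin x$. By (2.3) and (2.6), $cU_x+c_xY$ has vanishing moments when $U\in\mathcal X$. So the moments solve a homogeneous linear ODE and remain zero.

We now freeze $c$ and iterate. For small $\tau$ the iterates are bounded in $C^1$ and contract in $L^\infty$. The same difference estimate gives uniqueness and Lipschitz dependence. Continuity of $U_x$ and continuous dependence in $C^1$ follow by integrating (2.7).

Finally, $U\mapsto Y$ and $U\mapsto(c,c_x)$ satisfy tame estimates in $C^j([0,\tau]\times[-\frac\pi2,\frac\pi2])$. Indeed, the operator $G\mapsto x^{-2}\int_0^xx'^2G\,dx'$ regains the derivative lost in dividing $Y$ by $x$. The lines $x=\pm\pi/2$ are noncharacteristic, and $\partial_t$ preserves the condition $U(\pi/2)=-U(-\pi/2)$. For admissible data the iterates are constant near the corners, so all compatibility conditions hold. The usual induction on $j$ therefore bounds every $C^j$ norm as long as the $C^1$ norm is bounded. ∎

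**Lemma 2.3 (Subcritical estimate).** *Let $1<p<2$ and $\gamma=1-1/p$. Suppose that on $[t_0,t_0+\tau]$, with $\tau\le1$, we have $\|U_x\|_{L^p}\le N$, $|m|\le|x|/10$ and $c\ge c_0$. If $H=c_0^{-1}N^2\tau^{2\gamma}$ is small in terms of $p$, then on this interval*
$$\|U_x(t)\|\le(1+C_pH)\|U_x(t_0)\|,$$
*both in $L^p$ and in $L^\infty$.*

*Proof.* Let $\mathcal M$ be the Hardy–Littlewood maximal operator. By the averaging property of $R$,
$$|Y(\pm x)|\lesssim\min\big(N|x|^\gamma,\ |\sin2x|\,\mathcal MU_x(x)\big),\qquad|m|\lesssim N^2|x|^{1+2\gamma}. \tag{2.9}$$
By (2.2) and (2.8), $|c_x|\lesssim N^2|x|^{2\gamma-1}$ and $|Q|\lesssim N^2|x|^{2\gamma-1}\mathcal MU_x$.

A ray covers a distance at most $\tau$, at speed at least $c_0$. So the time integral of $N^2|x|^{2\gamma-1}$ along it is $\lesssim_pH$. Starting the rays at $t_0$, we get $\beta=1+O_p(H)$. By (2.7), the function $W^*=\sup_t|W|$ satisfies
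$$W^*\le|W(t_0)|+C_pH\,\mathcal MW^*.$$
The claim follows because $\mathcal M$ is bounded on $L^p$ and on $L^\infty$. ∎

**Corollary 2.4.** *Let $p,\gamma$ be as above.*

*(a) If $\|U_x\|_{L^p}\le N$ and $|m|\le|x|/10$ on $[0,T)$, then $\|U\|_{C^1}$ is bounded there in terms of $p,N,T$ and $\|U(0)\|_{C^1}$.*

*(b) If $\|U_x(0)\|_{L^p}\le N$, $\tau\le1$, and $N^2\tau^{2\gamma}+M/\tau$ is small in terms of $p$, then the solution exists on $[0,\tau]$, with $\|U_x\|_{L^p}\le2N$ and $c\ge1/2$.*

*(c) Theorem 1.1(ii) holds for this $p$.*

*Proof.* By (2.8) and (2.9), $-\log c\lesssim\int_0^{\pi/2}mx^{-2}dx\lesssim_pN^2$. Iterating Lemma 2.3 on short intervals gives (a).

For (b), as long as $\|U_x\|_{L^p}\le2N$ we have $|m|\lesssim\min(N^2|x|^{1+2\gamma},M)$. So $|m/x|$ and $-\log c$ are small, and Lemma 2.3 improves the bound $2N$.

For (c), a small norm $N$ grows at most by a factor $1+C_pN^2$ per unit time. ∎

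## 3 Multiscale data and bootstrap assumptions

Set $\sigma=1/20$. We choose, in this order, a small $\delta$, a large $K$, a small $\alpha$ with $K\alpha\le\delta^2$, and a large $G$ with $e^{-G/3}\le\delta$. The free parameters are an integer $n\ge1$, a number $J\ge G/\alpha$, and an amplitude $a>0$. **Implicit constants depend on none of $\delta,K,\alpha,G,n,J,a$.**

**The data.** Let $\lambda=e^{-J-G}$ and fix a nonzero $\psi\in C_c^\infty(\frac12,1)$. For $|\xi|\le\pi/2$ we set $U(0,1+\xi)=aF(\xi)$, where
$$F(\xi)=\psi_J(\xi)\,|\xi|^\alpha\sin(20\log|\xi|)+e^{-\alpha J+\sigma G/2}\,\psi(\xi/\lambda)+F_0(\xi). \tag{3.1}$$
Here $\psi_J$ is a smooth cutoff supported in $[-\frac12,-\frac14e^{-J}]$, equal to $1$ on $[-e^{-1},-\frac12e^{-J}]$, with $|\psi_J'|\lesssim|\xi|^{-1}$. We call the second term the *pulse*. The function $F_0$ is chosen in a fixed two-dimensional subspace of $C_c^\infty(-\frac34,-\frac12)$ so that $U(0)\in\mathcal X$. By (2.1), the corresponding $(\Phi,\Pi)$ is admissible and supported in $[\frac14,\frac54]$.

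Define the envelope
$$f(\xi)=\begin{cases}|\xi|^\alpha,&|\xi|\ge e^{-J},\\ e^{-\alpha J}(e^J|\xi|)^{-\sigma/2},&\lambda\le|\xi|\le e^{-J},\\ e^{-\alpha J+\sigma G/2}(|\xi|/\lambda)^{\sigma/2},&|\xi|\le\lambda.\end{cases}$$
Then $|F|\lesssim f$ and $|F'|\lesssim f/|\xi|$. Since $J\ge G/\alpha$, we have $f(\lambda)\le\lambda^{\alpha/2}$. Therefore, uniformly in $J$,
$$\|F'\|_{L^p}\lesssim_\alpha1\qquad\text{for }p=\frac2{2-\alpha}. \tag{3.2}$$

**Rays and passes.** We label rays by $X(0,\xi)=1+\xi$. The *reference ray* is $X_0(t)=X(t,0)$. The equations are invariant under reparametrization of time. In Sections 3–5 we normalize time by $c(t,X_0(t))=1$, so that $X_0=1-t$.

The $j$-th *pass* is the time interval on which $z=X_0+(j-1)\pi$ lies in $[-\frac\pi2,\frac\pi2]$. During this pass we translate $x$ by $(j-1)\pi$, so that $X_0=z$. This changes at most the sign of $U$. The reference ray is ingoing for $z>0$ and outgoing for $z<0$. Put
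$$\ell(t,\xi)=|X(t,\xi)-z|,\qquad b(t,\xi)=af(\xi)\beta(t,\xi),\qquad d(x)=\operatorname{dist}(x,z+\pi\mathbb Z).$$

For $y\ge0$, let $t_j^\pm(y)$ be the time in the $j$-th pass at which $X(t,\pm e^{-y})=-z$. At this time the ray $\pm e^{-y}$ crosses the reference ray in physical space. We have $z>0$ at $t_j^-$ and $z<0$ at $t_j^+$. We define
$$\mu_j(y)=b\big(t_j^-(y),-e^{-y}\big)^2,\qquad T=t_n^-(J).$$
The self-interaction of a scale is measured by
$$I(\xi)=\int_0^T\rho(t,\xi)\,dt,\qquad\rho=\frac{b^2}{|z|}\min\Big(\frac{|z|}\ell,\frac\ell{|z|}\Big)^{1/2}\Big(1+\frac{|z|}{d(-X)}\Big)^{3\sigma}. \tag{3.3}$$
Finally, for $\xi>0$, let $\Delta(t,\xi)=U(t,X(t,\xi))-U(t,X(t,-\xi))$.

**Definition 3.1.** The solution is *controlled* if it exists on $[0,T]$ and satisfies there, for $0<|\xi|,|\xi'|\le\pi/2$ and $|x|\le\pi/2$:

- (C1) $|W-aF'|\le\delta af/|\xi|$;
- (C2) $|\Delta(t,\xi)/\beta(t,\xi)-\Delta(0,\xi)|\le\delta af$ for $\xi>0$;
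- (C3) $|\log\beta(t,\xi)-\log\beta(t,\xi')|\le\delta\big(1+\big|\log|\xi/\xi'|\big|\big)$;
- (C4) $|m|\le\delta|x|$;
- (C5) $I(\xi)\le K\alpha$.

Both main theorems will follow from the next result, which we prove in Sections 4 and 5.

**Theorem 3.2 (Cascade).** *There is $a_*>0$, with $na_*^2\lesssim K\alpha$, such that the solution is controlled for all $a\in(0,a_*]$. Moreover:*

*(i) for $a\le a_*$ and $j<n$ we have $\mu_j(J)\lesssim e^{Cn-2\alpha J}$, with $C$ absolute;*

*(ii) for $a=a_*$ we have $\mu_n(J)+e^G\sum_{j<n}\mu_j(J)>2\alpha$.*

## 4 Estimates at fixed time

In this section the solution is controlled. By (C3) and the identity $\int_{-\pi/2}^{\pi/2}\beta^{-1}d\xi=\pi$,
$$\ell=(1+O(\delta))\frac{|\xi|}\beta,\qquad\beta=1+O(\delta)\ \text{ for }|\xi|\ge e^{-1}. \tag{4.1}$$
In particular $d(X)\asymp\ell$.

Define the amplitude at distance $s$ from the reference ray by $B(\ell(t,\xi))=b(t,\xi)$ for $\xi>0$, and extend $B$ as a constant for larger $s$. By (C3) and the definition of $f$, we have $B(\ell)\asymp b$ for both signs of $\xi$, and
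$$B(1)\asymp a,\qquad\frac{B(s)}{B(s')}\lesssim\max\Big(\frac s{s'},\frac{s'}s\Big)^\sigma. \tag{4.2}$$

By (C1) and (C2), $|U_x|\lesssim B(d)/d$ and $|\Delta|\lesssim b$. We integrate the first bound on each side of $z$, and connect the two sides by the second. For each $s\le3\pi/4$ this gives a constant $u_s$ such that
$$|U(x)-u_s|\lesssim B(s)\big(s/d(x)\big)^\sigma\qquad\text{for }|x-z|\le s. \tag{4.3}$$
By antiperiodicity $2U(X(t,\frac\pi2))=\Delta(t,\frac\pi2)$. So we also have $|U|\lesssim B(1)d^{-\sigma}$ everywhere.

**Lemma 4.1 (Pointwise bounds).** *Let $|x|\le\pi/2$, $D=|x|+|z|$ and $d_*=\min(d(x),d(-x))$. Then*
$$|Y|\lesssim B(D)\frac{|x|}D\Big(\frac D{d(x)}\Big)^\sigma,\qquad|m|\lesssim B(D)^2\frac{|x|^3}{D^2},\qquad c\lesssim\Big(\frac D{|z|}\Big)^\sigma,$$
$$|c_x|\lesssim c\frac{B(D)^2}D,\qquad|c_{xx}|\lesssim c\frac{B(D)^2}{D^2}\Big(\frac D{d_*}\Big)^{2\sigma},\qquad|Q|\lesssim c\frac{B(D)^3}{D^2}\Big(\frac D{d_*}\Big)^{3\sigma}.$$

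*Proof.* If $|x|\le|z|/2$, then $|U_x|\lesssim B(D)/D$ on $\mathcal I_x$, which gives the bound on $Y$. Otherwise $|x|\asymp D$. We then use (4.3) with $s=D$ if $|x|\le\pi/4$, and the bound on $|U|$ if $|x|>\pi/4$. In both cases the average of $d^{-\sigma}$ over $\mathcal I_x$ is $\lesssim d(x)^{-\sigma}$, so $R$ obeys the same estimate as $U$.

The bound on $m$ follows by integration, using (4.2).

By (C4) and (2.8), $|c_x/c|\lesssim\delta/|x|$. Since $c(z)=1$ and $c$ increases with $|x|$, this bounds $c$.

The last three estimates follow from (2.8) and (2.2). In the product $c_xR_x$, the factor $|x|\cos^2x$ coming from $c_x$ absorbs $1/|\sin2x|$. ∎

In particular $c(t,\pi/2)\lesssim|z|^{-\sigma}$. Hence
$$\text{each pass lasts }O(1)\text{ in the time at infinity.} \tag{4.4}$$

The next lemma says that larger scales act on a given scale by a pure blueshift, up to errors of relative size $\rho$.

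**Lemma 4.2 (Locality in scale).** *Along the ray $\xi$,*
$$|\partial_t\log\beta|\lesssim\rho\ \text{ if }\ell\ge|z|,\qquad|\partial_t\log\beta-c_x(z)|\lesssim\rho\ \text{ if }\ell\le4|z|, \tag{4.5}$$
$$|\partial_tW|\lesssim\rho\,af/|\xi|,\qquad|\partial_t(\Delta/\beta)|\lesssim\rho\,af. \tag{4.6}$$

*Proof.* We apply Lemma 4.1 at $x=X$ modulo $\pi$. There $D\asymp\ell+|z|$ and $D/d(-x)\lesssim1+|z|/d(-x)$. By (2.7) and (4.1), the first bound in (4.6) is equivalent to $\ell|Q|\lesssim\rho b$. By (2.5), $\Delta_t$ is the difference of the values of $c_xY$ on the rays $\pm\xi$.

*Case $\ell\ge|z|$.* Here $D\asymp\ell$, $|Y|\lesssim b$, and
$$\frac{cb^2}\ell\lesssim\frac{b^2}{|z|}\Big(\frac{|z|}\ell\Big)^{1-\sigma}.$$
So $|c_x|\lesssim\rho$ on both rays $\pm\xi$, and $\ell|Q|+|\Delta_t|+|c_x\Delta|\lesssim\rho b$. This proves all the claims.

*Case $\ell\le4|z|$.* Here $D\asymp|z|$, $c\lesssim1$ and $B(D)\lesssim b(|z|/\ell)^\sigma$. Since $1-6\sigma>1/2$,
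$$\ell|Q|\lesssim\frac{b^3}{|z|}\Big(\frac\ell{|z|}\Big)^{1-6\sigma}\Big(1+\frac{|z|}{d(-X)}\Big)^{3\sigma}\lesssim\rho b .$$
Integrating the bound on $c_{xx}$ gives, for $|s|\lesssim|z|$,
$$|c_x(z+s)-c_x(z)|\lesssim\frac{B(|z|)^2}{|z|}\Big|\frac sz\Big|^{1-2\sigma}. \tag{4.7}$$
This proves (4.5). Finally,
$$\Delta_t-c_x(z)\Delta=\int_{X(t,-\xi)}^{X(t,\xi)}\big[(c_x-c_x(z))U_x+Q\big]dx .$$
By (4.7), the bound $|U_x|\lesssim B(d)/d$ and Lemma 4.1, the right side is $\lesssim b^3|z|^{-1}(\ell/|z|)^{1-6\sigma}\lesssim\rho b$. Together with (4.5), this gives the second bound in (4.6). ∎

## 5 The blueshift cascade

In Sections 5.1 and 5.2 the solution is again controlled.

### 5.1 The effect of one pass

The quantity $X+z$ decreases in time, and $\ell(t,\xi)/\ell(t,-\xi)=1+O(\delta)$. So for $|\xi|=e^{-y}$, (4.5) gives
$$\partial_t\log\beta=\begin{cases}O(\rho)&\text{on }[t_j^-(y),t_j^+(y)],\\ c_x(z)+O(\rho)&\text{on the rest of the }j\text{-th pass}.\end{cases} \tag{5.1}$$
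All passes are understood to be intersected with $[0,T]$.

**Lemma 5.1 (Self-interaction).** *Let $|\xi|=e^{-y}\le1$.*

*(a) If $t_j^-(y)\le T$, then the integral of $\rho$ over the $j$-th pass is $\asymp\mu_j(y)$. Moreover $b^2\asymp\mu_j(y)$ on $[t_j^-(y),t_j^+(y)]$.*

*(b) If $y\ge J$, then*
$$I(\xi)\lesssim\mu_n(J)\Big(\frac{\ell(T,\xi)}{z(T)}\Big)^{1/2-2\sigma}+e^G\sum_{j<n}\mu_j(J). \tag{5.2}$$

*(c) We have $na^2\lesssim K\alpha$. The labels $1\le|\xi'|\le\pi/2$ satisfy $I(\xi')\lesssim\sum_{j\le n}\mu_j(0)$.*

*Proof.* We first deal with the last factor in (3.3). We have $d(-X)=\operatorname{dist}(X+z,\pi\mathbb Z)$. During a pass, $X+z$ decreases by at most $3\pi$, at speed at least $1$. So this factor has integral $\lesssim\zeta$ over the times of the pass at which $\zeta\le|z|\le2\zeta$.

(a) Let $z_j=z(t_j^-(y))$. By (5.1) and (C5), $\beta$ changes by a bounded factor on $[t_j^-,t_j^+]$. Hence $b^2\asymp\mu_j(y)$ and $\ell\asymp z_j$ there. In particular $|z(t_j^+)|\asymp z_j$.

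Elsewhere in the pass we use $|c_x(z)|\lesssim\delta/|z|$. It shows that $b^2/\mu_j(y)$, $\ell/z_j$ and their inverses are $\lesssim(1+|z|/z_j)^{C\delta}$. Summing over dyadic ranges of $|z|$ gives the upper bound. The times with $z_j\le z\le\frac32z_j$ give the lower bound.

(b) For $j<n$, compare the labels $e^{-y}$ and $e^{-J}$ at the time when $z=0$. By (a), (C3) and the definition of $f$, we get $\mu_j(y)\lesssim e^G\mu_j(J)$.

In the last pass $z\ge z(T)$, and we argue as in (a), comparing with the time $T$. The integral of $\rho$ is $\lesssim b(T,\xi)^2(\ell(T,\xi)/z(T))^{1/2}$. Now use (4.2).

(c) By (4.1), $b\asymp a$ and $\ell\asymp1$ for labels of size at least $1$. So $I(\xi')\lesssim na^2\asymp\sum_j\mu_j(0)$. This sum is $\lesssim K\alpha$ by (a) and (C5). ∎

The following asymmetry drives the instability.

**Lemma 5.2 (Mass inside the reference ray).** *Let $0\le y\le J$.*

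*(a) At $t=t_j^-(y)$ we have $m(z)/z\lesssim\mu_j(y)$. If $y\ge1$, then $m(z)/z\asymp\mu_j(y)$.*

*(b) At $t=t_j^+(y)$, for $j<n$, we have $m(z)/z\lesssim\delta\mu_j(y)$.*

*Proof.* At these times $|z|\le\frac12+O(\delta)$ and $B(|z|)^2\asymp\mu_j(y)$. Also $|m(z)|\asymp\int_{-|z|}^{|z|}Y^2$.

(a) The upper bound is in Lemma 4.1. For the lower bound, note that the rays with labels in $[-e^{-y},-\frac34e^{-y}]$ lie in $E=[-z,-z/3]$. On these labels the phase $20\log|\xi|$ ranges over an interval longer than $5\pi/3$. It therefore covers a whole interval on which the cosine has one sign and modulus at least $1/2$.

By (3.1) and (C1), $U_x$ then has one sign and modulus $\gtrsim B(z)/z$ on a subinterval of $E$ of length $\gtrsim z$. Thus, for every constant $u$,
$$\|U-u\|_{L^2(E)}^2\gtrsim B(z)^2z.$$
On the other hand $U=Y+R$, and (2.2) gives $\|U-R(-z)\|_{L^2(E)}\lesssim\|Y\|_{L^2(-z,z)}$. This proves the lower bound.

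(b) Now the interval $[z,|z|]$ consists of the rays with labels in $[0,e^{-y}]$. For labels $\xi\ge\lambda$ we have $F'=0$, so (C1) gives
$$|U(x)-U(|z|)|\lesssim\delta B(|z|)\big(|z|/d(x)\big)^\sigma .$$
The labels in $[0,\lambda]$ occupy a length $\lesssim e^{-G/2}|z|$, and there the same bound holds without $\delta$. Hence
$$\|U-U(|z|)\|_{L^2(z,|z|)}^2\lesssim(\delta^2+e^{-G/3})B(|z|)^2|z|.$$
On this interval $Y$ is unchanged when a constant is subtracted from $U$. By Hardy's inequality, $\|Y\|_{L^2(z,|z|)}^2$ obeys the same bound. ∎

**Proposition 5.3 (Growth law).** *For $j\le n$ and $0\le y\le J$,*
$$\log\mu_j(y)=2\log a-2\alpha y+\sum_{i\le j}\int_0^yg_i^--\sum_{i<j}\int_0^yg_i^++O(1). \tag{5.3}$$
*Here $0\le g_i^-\lesssim\mu_i$ and $0\le g_i^+\lesssim\delta\mu_i$ on $[0,J]$, and $g_i^-\asymp\mu_i$ on $[1,J]$.*

*Proof.* Integrate (5.1) along the ray $-e^{-y}$, from $0$ to $t_j^-(y)$. The terms $O(\rho)$ contribute $O(1)$ by (C5). The times outside the intervals $[t_i^-(0),t_i^+(0)]$ have $|z|\gtrsim1$, and contribute $O(na^2)=O(1)$.

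What remains is the integral of $c_x(z)$ over the intervals $[t_i^-(0),t_i^-(y)]$ for $i\le j$, and $[t_i^+(y),t_i^+(0)]$ for $i<j$. By (2.8), $c_x(z)$ is nonnegative on the first family and nonpositive on the second.

We change variables by $t=t_i^\pm(y')$. Differentiating $X(t,\pm e^{-y'})+z=0$, and using $c(\pm z)=1$, gives
$$\Big|\frac{dt_i^\pm}{dy'}\Big|=\frac{e^{-y'}}{2\beta}\asymp|z|.$$
So (5.3) holds with $g_i^\pm=2|c_x(z)|\,|dt_i^\pm/dy'|\asymp m(z)/z$. Lemma 5.2 gives the stated bounds. ∎

### 5.2 Improving the bootstrap assumptions

**Proposition 5.4.** *Suppose that*
$$\mu_n(J)+e^G\sum_{j<n}\mu_j(J)\le2\alpha. \tag{5.4}$$
*Then (C1)–(C5) hold with their right sides halved.*

*Proof.* STEP 1: (C1)–(C4). Integrating (4.6) gives
$$|W-aF'|\lesssim I(\xi)\,af/|\xi|,\qquad|\Delta/\beta-\Delta(0,\xi)|\lesssim I(\xi)\,af. \tag{5.5}$$
Since $I\le K\alpha\le\delta^2$, this improves (C1) and (C2).

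If $\frac12\le|\xi/\xi'|\le2$, then at each time one of the two cases of (4.5) applies to both rays. So $|\log\beta(t,\xi)-\log\beta(t,\xi')|\lesssim K\alpha$. Chaining over dyadic scales improves (C3).

By Lemma 4.1, $|m/x|\lesssim B(D)^2$ with $D\ge|z|$. If $D\gtrsim1$, this is $\lesssim a^2\lesssim K\alpha$. Otherwise choose a label $\pm e^{-y}$, of sign opposite to $z$, with $\ell=2D$. Then $t\in[t_j^-(y),t_j^+(y)]$, and Lemma 5.1(a) gives $B(D)^2\asymp\mu_j(y)\lesssim K\alpha$. This improves (C4).

STEP 2: (C5). Let $S_j=\sum_{i\le j}\mu_i$ and $S_0=0$. By Lemma 5.1(a), $S_n(y)\asymp I(\pm e^{-y})\le K\alpha$ on $[0,J]$.

Subtract (5.3) at two points $y\le y'\le J$, and recall that $\delta$ is small. For an absolute constant $c_1>0$ we get
$$\mu_j(y')\gtrsim\mu_j(y)\exp\Big(-2\alpha(y'-y)+c_1\int_y^{y'}S_j\Big). \tag{5.6}$$
The range $[0,1]$, where we have no lower bound on $g_i^-$, only affects the implicit constant. In particular,
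$$S_j(y')\gtrsim S_j(y)\qquad\text{for }y\le y'\le\min(y+1/\alpha,J). \tag{5.7}$$

Let $y\le J-1/\alpha$. Inserting (5.7) into (5.6) gives $\mu_j(y+1/\alpha)\gtrsim\mu_j(y)S_j(y)/\alpha$. Summing over $j$,
$$K\alpha\gtrsim S_n(y+1/\alpha)\gtrsim\frac1\alpha\sum_{j\le n}\big(S_j(y)-S_{j-1}(y)\big)S_j(y)\ge\frac{S_n(y)^2}{2\alpha}.$$
So $S_n(y)\lesssim\sqrt K\,\alpha$.

For $J-1/\alpha\le y\le J$, (5.7) and (5.4) give $S_n(y)\lesssim\alpha$. For $y\ge J$, (5.2) and (5.4) give $I(\pm e^{-y})\lesssim\alpha$. Labels larger than $1$ are covered by Lemma 5.1(c).

Thus $I\lesssim\sqrt K\,\alpha$ for all labels. This improves (C5) when $K$ is large. ∎

### 5.3 Proof of Theorem 3.2

Fix $n$ and $J$. As $a\to0$, the solution exists on $[0,T]$ and is $O(a)$ in $C^1$. Also $\log\beta=O(a^2)$ and $W-aF'=O(a^3)$. Here the constants may depend on all parameters except $a$. Since $f/|\xi|$ is bounded below, the solution is controlled for small $a$.

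Let $a_*$ be the supremum of the $a'$ such that the solution is controlled for all $a\le a'$. By Lemma 5.1(c), $na_*^2\lesssim K\alpha$.

By Proposition 2.2, the time $T$ and the best constants in (C1)–(C5) depend continuously on $a>0$, as long as the solution exists on $[0,T]$. For (C1) and (C2) we use again that $f/|\xi|$ is bounded below. For (C5), note that $\beta$ and $1/\beta$ are bounded for a $C^1$ solution. So the singularities of $\rho$ are uniformly integrable, and $I(\xi)=O(f(\xi)^2)\to0$ as $\xi\to0$, locally uniformly in $a$.

For controlled solutions, (C3) and the definition of $f$ give
$$B(s)\lesssim_{J,G}a\,s^{\sigma/4}. \tag{5.8}$$
Hence $U_x$ is bounded in $L^{p_0}$, where from now on
$$p_0=\frac{100}{99},\qquad\gamma_0=1-\frac1{p_0}=\frac1{100}<\frac\sigma4 .$$
By (4.4) and Corollary 2.4(a), the solutions with $a<a_*$ are uniformly bounded in $C^1$. They therefore extend beyond $T$ for a uniform time, with a uniform bound. It follows that the solution with $a=a_*$ exists on $[0,T]$ and is controlled.

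If (5.4) held at $a_*$, Proposition 5.4 and continuity would give controlled solutions for slightly larger $a$. This contradiction proves (ii).

For (i), let $\Theta_j(y)=\int_0^y\mu_j$. For $j<n$, subtracting (5.3) for $j$ from (5.3) for $j+1$ gives
$$\mu_je^{-C\delta\Theta_j}\lesssim\mu_{j+1}e^{-c_1\Theta_{j+1}}.$$
Integrating over $[0,J]$, we find
$$\frac{1-e^{-C\delta\Theta_j(J)}}{C\delta}\lesssim1 .$$
Since $\delta$ is small, $\Theta_j(J)\lesssim1$ for all $j<n$. Inserting this into (5.3) proves (i). ∎

## 6 Formation of a trapped sphere

Fix $n$. By Theorem 3.2(i), we can take $J$ so large that
$$e^{2G}\sum_{j<n}\mu_j(J)\le\alpha\qquad\text{for all }a\le a_*. \tag{6.1}$$
By Theorem 3.2(ii), $\mu_n(J)>\alpha$ at $a=a_*$. Since $\mu_n(J)\to0$ as $a\to0$, we can fix $a\le a_*$ with $\mu_n(J)=\alpha$.

### 6.1 The last slice

At time $T$, set
$$z_*=z(T),\qquad h=\ell(T,\lambda),\qquad P=b(T,\lambda).$$
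Thus the pulse has amplitude $P$ and lies in $[z_*,z_*+h]$. We have $z_*\lesssim e^{-J/2}$, $h\lesssim e^{-G/2}z_*$ and $B(z_*)\asymp\sqrt\alpha$. By (C3) and (4.2),
$$P\gtrsim\sqrt\alpha\,e^{\sigma G/4},\qquad P^2h\lesssim\alpha z_*. \tag{6.2}$$
Since $G$ is chosen after $\alpha$, we may assume that $P$ exceeds any given absolute constant.

**Lemma 6.1.** *At time $T$,*
$$\|U_x\|_{L^{p_0}(-z_*,z_*)}\lesssim\sqrt\alpha\,z_*^{-\gamma_0}. \tag{6.3}$$
*For $z_*\le x\le z_*+h$ we have $|Y(x)|\lesssim P$ and $|Y(-x)|\lesssim\sqrt\alpha$. Moreover $\int_{z_*}^{z_*+h}Y^2\gtrsim P^2h$.*

*Proof.* The interval $[-z_*,z_*]$ consists of the labels in $[-e^{-J},0]$. For these labels, (4.2), (C3) and the definition of $f$ give
$$b\lesssim\sqrt\alpha\,\min\big((\ell/z_*)^{-\sigma},\ e^{\sigma G}(\ell/z_*)^{\sigma/4}\big).$$
We multiply the first term of (5.2) by the first bound, and the second term by the second. By (6.1), this gives $I\,b\lesssim\sqrt\alpha(\ell/z_*)^{\sigma/4}$.

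Since $F'=0$ on $[-\frac14e^{-J},0]$, (5.5) yields, on these labels,
$$|U_x|\lesssim\sqrt\alpha\,(\ell/z_*)^{\sigma/4}\,\ell^{-1}.$$
On the remaining labels $\ell\asymp z_*$, so the same bound holds. As $\gamma_0<\sigma/4$, (6.3) follows. In particular $|Y(z_*)|\lesssim\sqrt\alpha$.

Now let $z_*\le x\le z_*+h$. Lemma 4.1 gives $|Y(-x)|\lesssim\sqrt\alpha$. Together with (2.2), it also shows that $R$ varies by $O(\sqrt\alpha)$ on this interval. Therefore
$$Y(x)=U(x)-U(z_*)+O(\sqrt\alpha).$$
For $s\le h$ we have $B(s)\lesssim P(s/h)^{\sigma/4}$, so $|U(x)-U(z_*)|\lesssim P$. Finally, by (3.1) and (C1), $U_x$ has one sign and modulus $\gtrsim P/h$ on a subinterval of length $\gtrsim h$. This gives the lower bound. ∎

We next exclude a singularity forming inside the pulse before the pulse collapses. Let $\underline C$ be the future ingoing light cone of the sphere $\{t=T,\ x=z_*\}$.

**Lemma 6.2 (Regularity of the interior).** *The development of the ball $\{t=T,\ 0\le x\le z_*\}$ is smooth up to $\underline C$, and $\underline C$ reaches the centre. On $\underline C$,*
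$$|Y(\pm x)|\lesssim\sqrt\alpha\,(x/z_*)^{\gamma_0},\qquad0\le m\lesssim\alpha r.$$

*Proof.* Extend $U(T,\cdot)-U(T,0)$ from $[-z_*,z_*]$ to a smooth function supported in $[-2z_*,2z_*]$ which still obeys (6.3). Its moments are $O(\sqrt\alpha z_*)$. Cancel them by a smooth function of that size supported in $[\frac14,\frac12]$.

The resulting $\tilde U\in\mathcal X$ satisfies $|\tilde Y|\lesssim\sqrt\alpha\min(1,z_*/|x|)$. So its total mass is $\lesssim\alpha z_*$. Corollary 2.4(b) applies with $p=p_0$ and $\tau=2z_*$, and in this time the ray from $z_*$ reaches the centre. The stated bounds for this solution follow from (2.9).

On $[-z_*,z_*]$ we have $\tilde Y=Y$. So the two sets of Cauchy data agree on the ball, up to an additive constant in $\phi$. By domain of dependence, so do their developments. ∎

### 6.2 Collapse of the pulse

Let $\Sigma=\{t=T,\ z_*\le x\le z_*+h\}$ and $r_*=\tan z_*$. We use double null coordinates, $g=-\Omega^2du\,dv+r^2g_{\mathbb S^2}$, with $v=r-r_*$ on $\Sigma$. Then $v=0$ on $\underline C$, and on $\Sigma$ the coordinate $v$ ranges over $[0,h']$ with $h'\asymp h$. Put
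$$\nu=-r_u,\qquad\kappa=\frac{\Omega^2}{4\nu},\qquad\theta=r\phi_v,\qquad q=\frac{r\phi_u}\nu,\qquad V=2r+\frac{2m}{r^2}.$$
In these variables (1.1) reads
$$r_v=\kappa\Big(1+r^2-\frac{2m}r\Big),\quad m_v=\frac{\theta^2}{2\kappa},\quad\nu_v=\kappa V\nu,\quad q_v=\frac\theta r-\kappa Vq, \tag{6.4}$$
$$\partial_u\log\kappa=\frac{q^2}r\,r_u,\qquad\theta_u=\frac{r_vq}r\,r_u. \tag{6.5}$$
This semilinear characteristic system is regular where $r>0$. Its solution continues smoothly as long as the unknowns and $1/r$, $1/\kappa$ stay bounded. Note that $\nu$ stays positive.

On $\Sigma$ we have $r_v=\frac12$, so $\kappa=\frac12+O(\delta)$ and $\theta=\theta_\Sigma:=\frac12Y(x)\cos^2x$. On $\Sigma\cup\underline C$ we have $q=-Y(-x)\cos^2x$. By Lemmas 6.1 and 6.2 and (C4), there is an absolute constant $c_2\in(0,1)$ such that
$$|\theta_\Sigma|\lesssim P,\qquad\int_0^{h'}\theta_\Sigma^2\,dv\ge4c_2P^2h,$$
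$$|q|\lesssim\sqrt\alpha\,(r/r_*)^{\gamma_0}\quad\text{and}\quad0\le m\le r\qquad\text{on }\Sigma\cup\underline C.$$

Let $r_1=\frac13c_2P^2h$. By (6.2), $r_1<r_*$. Let $\{u=u_1\}$ be the outgoing cone which meets $\underline C$ at radius $r_1$.

**Proposition 6.3.** *The solution is smooth in the part of $\{0\le v\le h',\ u\le u_1\}$ to the future of $\Sigma$, and the sphere $(u_1,h')$ is trapped.*

*Proof.* We make the bootstrap assumptions $\frac14\le\kappa\le1$ and $|\theta-\theta_\Sigma(v)|\le1$.

An outgoing ray of the region starts on $\Sigma\cup\underline C$, at some radius $r_0\ge r_1$. Along it, (6.4) gives $0\le m\lesssim r_0+P^2h\lesssim r_0$. So $|r_v|\lesssim1$ as long as $r_0/2\le r\le2r_0$. Since $h\lesssim r_0/P^2$, the radius never leaves this range. Then $\int\kappa V\,dv\lesssim h/r_0\lesssim1$, which bounds $\nu$ and gives
$$|q|\lesssim\sqrt\alpha\,(r/r_*)^{\gamma_0}+Ph/r .$$

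Along an ingoing ray, $r$ decreases and stays in $[r_1/2,4r_*]$. So (6.5) gives
$$\Big|\log\frac\kappa{\kappa|_\Sigma}\Big|\le\int q^2\frac{dr}r\lesssim\alpha+P^{-2},\qquad|\theta-\theta_\Sigma|\lesssim\int|q|\frac{dr}r\lesssim\sqrt\alpha+P^{-1}.$$
This improves the bootstrap assumptions. Hence the solution exists in the whole region.

At $(u_1,h')$ we have $r\le2r_1<1$ and, since $P$ is large,
$$m\ge\frac12\int_0^{h'}\theta^2dv\ge c_2P^2h=3r_1 .$$
So $2m/r\ge3$, and $r_v<0$ by (6.4). Since also $r_u<0$, the sphere is trapped. ∎

**Proof of Theorem 1.1.** Take $p$ as in (3.2). The data just constructed satisfy $\|(\Phi,\Pi)\|_p\lesssim_\alpha a\lesssim n^{-1/2}$. This is at most $\varepsilon$ for a suitable $n\asymp_\alpha\varepsilon^{-2}$. By (4.4), the last slice is reached at a time $\lesssim n$, measured at infinity. Proposition 6.3 now proves (i). Item (ii) is Corollary 2.4(c). ∎

## 7 Growth of Sobolev norms

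We return to the time at infinity. We now fix $J$ and let $n\to\infty$.

**Lemma 7.1 (Large blueshift from small smooth data).** *Let $s\ge3$ and $\varepsilon,\Lambda_0>0$. There is a smooth solution on an interval $[0,T']$, with data of the form (3.1), such that $\|(\Phi,\Pi)(0)\|_{\mathcal H^s}\le\varepsilon/2$ and $1-A\le\varepsilon/2$. It has a ray which starts at a point $x_0\in(\frac12,1)$ and satisfies, at time $T'$, $\beta\ge\Lambda_0$ and $0<|X|<1$ modulo $\pi$.*

*Proof.* Take $a=a_*$, and let $\Lambda$ be the largest of the numbers $\beta(t_j^-(J),-e^{-J})$, $j\le n$. By Theorem 3.2,
$$2\alpha<e^G\,na_*^2\,e^{-2\alpha J}\Lambda^2\lesssim K\alpha\,e^{G-2\alpha J}\Lambda^2 .$$
So we can fix $J$, independently of $n$, such that $\Lambda\ge\Lambda_0$. Let $T'$ be a time at which this maximum is attained.

The smooth profile $F$ is now fixed, and $a_*\lesssim n^{-1/2}$. So the data tend to zero in $\mathcal H^s$ as $n\to\infty$. By Lemma 4.1 and (5.8), $1-A$ tends to zero uniformly as well. ∎

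**Proof of Theorem 1.2.** Let $U$ be the solution of Lemma 7.1, and let $\Lambda\ge\Lambda_0$ be the final value of $\beta$ on its ray. We add to the data the wave packet
$$w_0=\eta N^{-s-1/2}(\partial_x^2+1)\big[\psi(N(x-x_0))\big],$$
extended antiperiodically, and let $N\to\infty$. Its moments vanish, so the new data are admissible and supported in $[\frac14,\frac54]$. The packet contributes $\lesssim_s\eta$ to the $\mathcal H^s$ norm. We fix $\eta=\eta(s,\varepsilon)>0$ so that this contribution is at most $\varepsilon/2$. Below, the constants $C$ may depend on $U$, but not on $N$.

Since $s\ge3$, $w_0\to0$ in $C^1$. By Proposition 2.2, the perturbed solution $\tilde U$ exists and is smooth on $[0,T']$ for large $N$, and $\tilde U\to U$ in $C^1$. In particular $1-\tilde A\le\varepsilon$, and $\tilde\beta\to\beta$ uniformly. The difference $w=\tilde U-U$ satisfies $\|w\|_\infty\le CN^{3/2-s}$ and
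$$w_t-\tilde cw_x-\tilde c_xw=E:=(\tilde c-c)U_x+(\tilde c_x-c_x)Y-\tilde c_x(\tilde R-R).$$
Integrating along the perturbed rays,
$$\frac{w(T',\tilde X(T',\xi))}{\tilde\beta(T',\xi)}=w_0(1+\xi)+\int_0^{T'}\frac{E(t,\tilde X)}{\tilde\beta}\,dt. \tag{7.1}$$

We claim that the last integral, multiplied by $N^{s-3/2}$, is bounded and equicontinuous in $\xi$. Indeed, $|E|\le CN^{3/2-s}$ everywhere. At distance at least $\zeta>0$ from $\frac\pi2\mathbb Z$, (2.2), (2.4) and the smoothness of $U$ give $|E_x|\le C_\zeta N^{3/2-s}$. Each ray spends a time at most $C\zeta$ within distance $2\zeta$ of $\frac\pi2\mathbb Z$. Finally, $\tilde X$ and $1/\tilde\beta$ are uniformly Lipschitz in $\xi$. This proves the claim.

Let $x_N$ be the final position of the perturbed ray starting at $x_0$. By (7.1), along a subsequence and locally uniformly in $\varsigma$,
$$N^{s-3/2}\,w(T',x_N+\varsigma/N)\to\eta\Lambda\,\psi''(\Lambda\varsigma)+\text{const}.$$
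By (2.2), the same rescaling of $\tilde R-R$ tends to a constant along a further subsequence. So the rescaling of $\tilde Y-Y$ has the limit above, up to a constant.

Recall that $\Phi+\Pi=Y\cot x$, and that $x_N$ converges to a point with $0<|x|<1$ modulo $\pi$. The rescaling preserves the $L^2$ norm of derivatives of order $s-1$. The smooth solution $U$ contributes $o(1)$ to this norm on an interval of length $O(1/N)$. By lower semicontinuity,
$$\liminf_{N\to\infty}\|(\tilde\Phi,\tilde\Pi)(T')\|_{\mathcal H^s}\gtrsim\eta\,\Lambda^{s-1/2}\,\|\psi^{(s+1)}\|_{L^2}$$
along the subsequence. Since $\eta$ does not depend on $\Lambda_0$, we can choose $\Lambda_0$ so that this lower bound exceeds $2/\varepsilon$. Taking $N$ large completes the proof. ∎
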